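\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\mN}{\mathcal N}
\newcommand{\mI}{\mathcal I}
\newcommand{\Grig}{\mathfrak G}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\cdq}{\operatorname{cd}_{\mathbb Q}}
\newcommand{\hdq}{\operatorname{hd}_{\mathbb Q}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Sym}{\operatorname{Sym}}
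\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}

\title[Intermediate growth in asymptotic dimension one]{Groups of intermediate growth with\\ asymptotic dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F69, 20F65; Secondary 20E08, 20E22, 20J05}


\keywords{intermediate growth, asymptotic dimension, complex of groups, Bestvina complex, graph product, rational cohomological dimension}

\begin{abstract}
We show that a finitely generated group of finite asymptotic dimension can have intermediate growth. Our examples have asymptotic dimension one and rational cohomological dimension two, and both values are the smallest possible. They are two-generated, residually finite torsion groups, and they fall into uncountably many quasi-isometry classes. Each is a direct limit of groups which, up to finite groups, are fundamental groups of simplices of finite groups. On a subgroup of finite index, every bonding map factors through a complex of finite groups whose Bestvina complex is a segment.
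\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a group with a finite generating set, and let $\gamma_G(r)$ be the number of elements of word length at most $r$. The group has \emph{intermediate growth} if $\gamma_G$ is bounded by no polynomial and is \emph{subexponential}, that is, $\log\gamma_G(r)/r\to 0$. The \emph{asymptotic dimension} $\asdim G$, introduced in \cite{Gro93}, is the least $n$ with the following property: for every $r$ one can colour $G$ with $n+1$ colours so that the monochromatic paths with steps of length at most $r$ have uniformly bounded diameter. We also consider two algebraic notions of dimension, the homological and cohomological dimensions $\hdq G$ and $\cdq G$ over the rationals.

The familiar finite dimensional groups, such as polycyclic groups, hyperbolic groups and lattices in Lie groups, have either polynomial or exponential growth. Groups of intermediate growth were discovered by Grigorchuk \cite{Gri84}, and the standard examples are infinite dimensional for a simple reason: they contain direct products of arbitrarily many infinite finitely generated groups. Smith \cite{Smi} proved along these lines that the first Grigorchuk group has infinite asymptotic dimension. On the algebraic side, Degrijse \cite{Deg} pointed out that none of the available amenable but not elementary amenable groups was known to have finite cohomological dimension over any field. This covers all the available groups of intermediate growth. One is led to the following question, which to our knowledge has been open for both notions of dimension.

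\begin{ques}\label{ques:main}
Must a finitely generated group of finite asymptotic dimension, or of finite rational cohomological dimension, have polynomial or exponential growth?
\end{ques}

Two cases are known. A finitely generated group with $\cdq G\leqslant 1$ is virtually free by Dunwoody's theorem \cite{Dun}, and so is a finitely presented group with $\asdim G\leqslant 1$ \cite{FW, Gen}. We show that the answer becomes negative immediately beyond these cases.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intromain}
There is a two-generated, residually finite torsion group $G$ of intermediate growth such that
\[\asdim G=1,\qquad \hdq G=1,\qquad \cdq G=2.\]
Given a subexponential function $\eta$, one can arrange that each of the inequalities $\gamma_G(r)\leqslant \exp(r^{0.77})$ and $\gamma_G(r)\geqslant \eta(r)$ holds for infinitely many $r$.
\end{theorem}

In particular, no direct product of two infinite finitely generated groups embeds into $G$, even coarsely. Taking powers of $G$, we find that intermediate growth is compatible with every positive value of the asymptotic dimension.

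\begin{corollary}[Corollary~\ref{cor:alldim}]
For every $n\geqslant 1$ there are uncountably many quasi-isometry classes of finitely generated torsion groups of intermediate growth and of asymptotic dimension $n$.
\end{corollary}

Our bound on homological dimension has a parallel in the work of Petrosyan and Prytu{\l}a \cite{PP}, which extends a construction of Bestvina \cite{Best}. They show that the standard fundamental domain of a simple complex of finite groups can be exchanged for a panel complex of minimal dimension, the \emph{Bestvina complex}, which depends only on the underlying poset. Their examples also illustrate that a finite group of symmetries can obstruct such a reduction. A similar reduction occurs for homomorphisms. If a homomorphism from a graph product has finite image on all proper special subgroups, then it defines a simplex of finite groups, typically of large dimension. Once the symmetries are discarded, the same homomorphism is carried by a subposet whose Bestvina complex is a segment. Discarding the symmetries costs only a finite index, which rational homology does not see. A direct limit of such homomorphisms therefore has rational homological dimension at most one.

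Two difficulties remain. The first is to repeat this step infinitely often without reaching a finite group. For this we introduce a class of finitely presented groups, called \emph{ample}, which surject onto graph products extended by finite groups, and which are reproduced by suitable simplices of finite groups. The second is to reduce the growth at the same time. We do this by making the graph products resemble an extension of a power of the Grigorchuk group on a large ball. The Schreier graphs of the Grigorchuk group are paths, and cutting such a path in half gives a two-colouring of the group. We arrange that its monochromatic components are governed by a subgroup which becomes finite in the next simplex of groups.

Several ingredients come from earlier work. The growth estimate rests on the inverted orbits of Bartholdi and Erschler \cite{BE}, who used them to extend the Grigorchuk group both by lamps and by finitary permutations. The groups $\Gamma_n$ of Section~\ref{sec:growth} have growth rates tending to $1$, in the spirit of the constructions of non-uniform exponential growth by Wilson \cite{Wil}, Nekrashevych \cite{Nek}, and Sauer and Schesler \cite{SS}. Making growth oscillate by means of finite quotients is an idea of Kassabov and Pak \cite{KP}. Lemma~\ref{lem:lift} goes back to Baumslag \cite{Bau}. The strategy of making more and more subgroups finite within a class of infinite groups was used, for a different class, by Ershov and Jaikin-Zapirain \cite{EJ}.

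Section~\ref{sec:scofgs} contains the two criteria by which we bound dimension. Ample groups are studied in Section~\ref{sec:ample}, and their quotients of slow growth in Section~\ref{sec:growth}. In Section~\ref{sec:limit} we pass to the limit.

\section{Simple complexes of groups and dimension of direct limits}\label{sec:scofgs}

We begin by attaching a simple complex of finite groups to a homomorphism from a graph product. We then explain how both kinds of dimension are controlled in a direct limit.\medskip

Graphs are simplicial, and we use the same letter for a graph and its vertex set. The star $\st(v)$ consists of the vertex $v$ and its neighbours. Quotients of a finitely generated group carry the image of its generating set, unless another one is specified.

Let $U$ be a finite group. The \emph{graph product} $U_\Lambda$ over a graph $\Lambda$ is generated by copies $U_v=\{x_v\mid x\in U\}$ of $U$, for $v\in\Lambda$, subject to the relations that $U_u$ and $U_v$ commute when $u$ and $v$ are adjacent. For $J\subseteq\Lambda$, the \emph{special subgroup} $U_J=\langle U_v\mid v\in J\rangle$ is the graph product over the full subgraph on $J$. If a group $P$ acts on $\Lambda$, we form $U_\Lambda\rtimes P$ using $px_vp^{-1}=x_{pv}$. For the complete graph on a $P$--set $\Omega$, this is the restricted wreath product $U\wr_\Omega P$.

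A \emph{simple complex of groups} over a finite poset $\mQ$ is a functor from $\mQ$ to groups and injective homomorphisms, and its \emph{fundamental group} is the colimit \cite[II.12]{BH}. Unlike \cite{PP}, we allow the homomorphisms to be surjective. The \emph{Bestvina complex} of $\mQ$ is a union of panels $B_J$, for $J\in\mQ$. The panel $B_J$ is a point if $J$ is maximal, and otherwise it is a compact contractible polyhedron of least dimension containing all $B_{J'}$ with $J<J'$ \cite[\S3]{PP}.

\begin{example}\label{ex:segment}
Let $\mQ$ consist of two maximal elements and one element below both. Its Bestvina complex can be taken to be a segment. The fundamental group of a simple complex of groups over $\mQ$ is an amalgamated product, and the translates of the segment form its Bass--Serre tree. If the local groups are finite, then the fundamental group is virtually free.
\end{example}

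\begin{lemma}\label{lem:simplex}
Let a finite group $P$ act on a finite graph $\Lambda$ which is not complete. Let $\mQ$ be the poset of proper subsets of $\Lambda$, and let $\phi\colon U_\Lambda\rtimes P\to L$ be a homomorphism such that $\phi(U_J)$ is finite for all $J\in\mQ$. Denote by $\Delta$ the fundamental group of the simple complex of groups $\{\phi(U_J)\}_{J\in\mQ}$. Then
\begin{enumerate}
\item $\Delta\rtimes P$ is a finitely presented quotient of $U_\Lambda\rtimes P$ through which $\phi$ factors,
\item $U_J$ has finite image in $\Delta$ for every $J\in\mQ$,
\item the map $U_\Lambda\to\Delta$ factors through a virtually free group.
\end{enumerate}
\end{lemma}

\begin{proof}
Every vertex and every edge of $\Lambda$ lies in a member of $\mQ$, so $U_\Lambda$ is the colimit of the groups $U_J$ over $\mQ$. Hence $\Delta$ is the quotient of $U_\Lambda$ by the normal closure of the subgroups $U_J\cap\ker\phi$. These are permuted by $P$, and each is finitely generated because it has finite index in $U_J$. This gives (1) and (2).

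Choose distinct non-adjacent vertices $u,v$, and let $\mQ_0\subseteq\mQ$ consist of the complements of $\{u\}$, $\{v\}$ and $\{u,v\}$. Every vertex and every edge still lies in a member of $\mQ_0$, so $U_\Lambda$ is also the colimit over $\mQ_0$. Thus $U_\Lambda\to\Delta$ factors through the fundamental group of $\{\phi(U_J)\}_{J\in\mQ_0}$, to which Example~\ref{ex:segment} applies.
\end{proof}

The Bestvina complex of $\mQ$ has dimension $|\Lambda|-1$, while that of $\mQ_0$ has dimension one. Since $\mQ_0$ need not be $P$--invariant, we make the following definition.

\begin{definition}
A homomorphism is \emph{virtually one-dimensional} if its restriction to some subgroup of finite index factors through a virtually free group.
\end{definition}

\begin{lemma}\label{lem:hd}
Let $G$ be the direct limit of a sequence $G_0\to G_1\to\cdots$ of virtually one-dimensional homomorphisms of countable groups. Then $\hdq G\leqslant 1$ and $\cdq G\leqslant 2$.
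\end{lemma}

\begin{proof}
Let $M$ be a $\Q G$--module and let $j\geqslant 2$. Homology commutes with direct limits, so any class in $H_j(G;M)$ comes from some $H_j(G_k;M)$. Let $N\leqslant G_k$ be a subgroup of finite index such that $N\to G_{k+1}$ factors through a virtually free group $\Pi$. By transfer, the class comes from $H_j(N;M)$, and hence from $H_j(\Pi;M)=0$. Thus $\hdq G\leqslant 1$. Every countable group satisfies $\cdq G\leqslant\hdq G+1$ \cite[Theorem~4.6]{Bie}.
\end{proof}

Now let $G$ be a finitely generated group. An \emph{$r$--path} in $G$ is a sequence $g_0,\dots,g_l$ with $|g_i^{-1}g_{i+1}|\leqslant r$ for all $i$. For a \emph{colouring} $\chi\colon G\to\{0,1\}$, put
\[M_r(\chi)=\{g_0^{-1}g_l\mid g_0,\dots,g_l\text{ is an $r$--path on which $\chi$ is constant}\}.\]
Thus $\asdim G\leqslant 1$ if and only if for every $r$ there is a colouring $\chi$ with $M_r(\chi)$ finite.

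\begin{lemma}\label{lem:colourquot}
If $\pi\colon G\to G'$ is a surjection and $\chi$ is a colouring of $G'$, then $M_r(\chi)=\pi(M_r(\chi\circ\pi))$.
\end{lemma}

\begin{proof}
The image of an $r$--path is an $r$--path, and every $r$--path in $G'$ lifts to an $r$--path in $G$. Both operations preserve colours.
\end{proof}

\section{Ample groups}\label{sec:ample}

Here we define the class of groups in which the induction takes place. We show that certain graph products have ample quotients, and that ample groups in turn surject onto graph products over very sparse graphs, extended by finite groups.

From now on $V$ denotes the alternating group $A_5$.

\begin{definition}\label{def:ample}
A group is \emph{ample} if it is finitely presented and surjects onto a wreath product $V\wr_\Omega C$, where $C$ is an infinite residually finite group acting transitively on $\Omega$ with finite stabilisers.
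\end{definition}

\begin{example}\label{ex:free}
The free group of rank two is ample. Indeed, let $x,y$ be generators of $V$ of orders $2$ and $3$. In $V\wr_\Z\Z$ both $x_0$ and $y_1$ are powers of $x_0y_1$, so this group is generated by $x_0y_1$ and the shift.
\end{example}

\begin{proposition}\label{prop:toample}
Let $\Lambda$ be a finite graph with at least two vertices whose complement is connected, and let a finite group $P$ act on $\Lambda$, transitively on vertices. Put $W=V\times V$. Then there is a surjection $\phi$ from $W_\Lambda\rtimes P$ onto a wreath product as in Definition~\ref{def:ample}, such that $\phi(W_J)$ is finite for every proper subset $J\subset\Lambda$.

In particular, the group $\Delta\rtimes P$ associated to $\phi$ by Lemma~\ref{lem:simplex} is ample.
\end{proposition}

\begin{proof}
We use the first factor of $W$ to build $C$ and the second to supply the lamps.

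Choose a closed edge path in the complement of $\Lambda$ which visits every vertex. Let $m$ be its length, and extend it to an $m$--periodic sequence $(v_i)_{i\in\Z}$. Consecutive terms are distinct and are not adjacent in $\Lambda$. Put $I_i=\{4i,4i+1,\dots,4i+4\}$, so that $I_i\cap I_j=\emptyset$ for $|i-j|\geqslant 2$. Let $V$ act on $I_0$ in the standard way, and transport this action to each $I_i$ by translation. Let $V_v$ act simultaneously on all $I_i$ with $v_i=v$, fixing the remaining integers. The groups at adjacent vertices have disjoint supports. We obtain a homomorphism $\beta$ from $V_\Lambda$ to the group of permutations of $\Z$ commuting with translation by $4m$. The latter group is isomorphic to $\Z^{4m}\rtimes S_{4m}$.

The action of $V_\Lambda$ on $\Z$ is transitive, so $\beta$ has infinite image. Suppose that $v\notin J$. Then $V_J$ preserves the half-line $(-\infty,4i]$ whenever $v_i=v$, and so it moves every integer by at most $4m$. Only finitely many permutations with this property commute with translation by $4m$. Hence $\beta(V_J)$ is finite.

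Let $K=\bigcap_{p\in P}p(\ker\beta)p^{-1}$, let $\pi\colon V_\Lambda\to V_\Lambda/K$ be the quotient map, and put $C=(V_\Lambda/K)\rtimes P$. The group $V_\Lambda/K$ embeds in a product of $|P|$ copies of $\beta(V_\Lambda)$. It follows that $\pi(V_J)$ is finite for every proper subset $J$, and that $C$ is infinite, finitely generated and virtually abelian. In particular, $C$ is residually finite.

Fix a vertex $o$. Its star is a proper subset of $\Lambda$, so the subgroup
\[H=\pi(V_{\st(o)})\rtimes\Stab_P(o)\]
is finite. Put $\Omega=C/H$ and define $\omega\colon\Lambda\to\Omega$ by $\omega(po)=pH$. This map is $P$--equivariant, and it is injective because $H\cap P=\Stab_P(o)$. The point $\omega(v)$ is fixed by $\pi(V_{\st(v)})$. Define $\phi\colon W_\Lambda\rtimes P\to V\wr_\Omega C$ to be the identity on $P$, and set
\[\phi((x,y)_v)=\pi(x_v)\,y_{\omega(v)}.\]
If $u\in\st(v)$, then $\pi(V_u)$ commutes with $V_{\omega(v)}$. If $u\neq v$, then $V_{\omega(u)}$ commutes with $V_{\omega(v)}$. So $\phi$ is a homomorphism. Its image contains $C$ and $V_{\omega(o)}$, hence it is surjective. Finally, for a proper subset $J$ the group $\phi(W_J)$ is finitely generated, and it is an extension of a locally finite group by the finite group $\pi(V_J)$. Therefore it is finite.
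\end{proof}

We turn to the opposite direction.

\begin{lemma}\label{lem:lift}
Let $U$ be a finite group and let $C$ act transitively on $\Omega$ with finite stabilisers. If a finitely presented group $G$ surjects onto $U\wr_\Omega C$, then it surjects onto $U_\Lambda\rtimes C$ for some locally finite $C$--invariant graph $\Lambda$ with vertex set $\Omega$.
\end{lemma}

\begin{proof}
The group $C$ is a quotient of $G$, so it is finitely generated. Enumerate the $C$--orbits of two-element subsets of $\Omega$, and let $\Lambda_i$ have the first $i$ orbits as its edges. These graphs are locally finite, since the stabilisers are finite. The wreath product is the direct limit of the finitely generated groups $U_{\Lambda_i}\rtimes C$ along surjections. As $G$ is finitely presented, the given map lifts to one of them. Each generator of that group agrees in the limit with the image of some element of $G$, and these finitely many equalities already hold at some later stage. At that stage the lift is surjective.
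\end{proof}

Proposition~\ref{prop:toample} uses two copies of $V$ and returns only one. The next lemma recovers as many copies as we need. This is where we use that $V$ is perfect.

\begin{lemma}\label{lem:regen}
Every ample group $G$ surjects onto $V^6\wr_C C$ for some infinite residually finite group $C$, acting on itself by left translation.
\end{lemma}

\begin{proof}
Take $C$ and $\Omega$ as in Definition~\ref{def:ample}. A quotient of a residually finite group by a finite normal subgroup is residually finite, so we may assume that the action is faithful. Then every $h\neq 1$ moves infinitely many points. Otherwise, the supports of the conjugates of $h$ would be infinitely many translates of a finite set. Only finitely many of them contain a given point, and the stabiliser of that point would be infinite.

By Lemma~\ref{lem:lift}, the group $G$ surjects onto $V_\Lambda\rtimes C$ for a locally finite invariant graph $\Lambda$ on $\Omega$.

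\begin{claim}
There are six finite sets of pairwise non-adjacent vertices which have the same size, lie in distinct $C$--orbits, and have trivial setwise stabilisers.
\end{claim}

Given points $u_0,\dots,u_{i-1}$, call a point $u$ \emph{admissible} if it is neither equal nor adjacent to any of them, and no pair $\{u_j,u\}$ lies in the orbit of a two-element subset of $\{u_0,\dots,u_{i-1}\}$. All but finitely many points are admissible. Successively choose admissible points $u_0,u_1,u_2$. Next, for each $h\neq 1$ fixing $u_2$, add an admissible point moved by $h$. Finish with one more admissible point $u_l$.

Suppose that $c\in C$ preserves $\{u_0,\dots,u_i\}$, where $i\geqslant 2$. If $cu_j=u_i$ for some $j<i$, choose $j'<i$ different from $j$. Then $c\{u_j,u_{j'}\}=\{u_i,cu_{j'}\}$ contradicts the admissibility of $u_i$. So $c$ fixes $u_i$. By downward induction, an element preserving $\{u_0,\dots,u_l\}$ fixes $u_2,\dots,u_l$, and thus it is trivial. There are infinitely many choices of $u_l$, whereas each orbit of finite sets has only finitely many members containing $u_0$. This proves the claim.

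Let $\Theta$ be the union of the six orbits. It is a free $C$--set, so $V\wr_\Theta C\cong V^6\wr_C C$. Each $u\in\Omega$ belongs to finitely many members of $\Theta$, and no member contains two adjacent vertices. Therefore the assignment
\[x_u\longmapsto\prod_{\tau\in\Theta,\ u\in\tau}x_\tau\]
and the identity on $C$ define a homomorphism $V_\Lambda\rtimes C\to V\wr_\Theta C$.

Let $\tau\in\Theta$, choose one element from each $V_u$ with $u\in\tau$, and form their iterated commutator. Its image is supported on the members of $\Theta$ that contain $\tau$, and the only such member is $\tau$ itself. The value at $\tau$ is the corresponding iterated commutator in $V$. Since $V$ is perfect, these values generate $V$. Hence the homomorphism is surjective.
\end{proof}

\begin{proposition}\label{prop:sparse}
Every ample group $G$ surjects onto a group $\Gamma=U_\Lambda\rtimes F$, where $U=V^6$, the group $F$ is finite, and $\Lambda$ is a left-invariant graph with vertex set $F$ satisfying $|F|>40\,|\st(1)|$.
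\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:regen} and \ref{lem:lift}, the group $G$ surjects onto $U_{\Lambda'}\rtimes C$, where $C$ is infinite and residually finite and $\Lambda'$ is a locally finite left-invariant graph on $C$. Take a finite quotient $F$ of $C$ which is injective on the star of $1$, and whose order is more than $40$ times the size of that star. Let $\Lambda$ be the image of $\Lambda'$.
\end{proof}

\section{Quotients of slow growth}\label{sec:growth}

Fix a group $\Gamma=U_\Lambda\rtimes F$ as in Proposition~\ref{prop:sparse}. In this section we construct quotients $\Gamma_n$ of $\Gamma$ to which Proposition~\ref{prop:toample} applies and whose balls are small. We then find colourings of $\Gamma$ adapted to these quotients.

\subsection{The Grigorchuk group}
The first Grigorchuk group $\Grig$ acts on binary sequences. It is generated by the involution $a$, which changes the first digit, and the involutions $b,c,d$ given by
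\begin{align*}
b(0w)&=0a(w), & c(0w)&=0a(w), & d(0w)&=0w,\\
b(1w)&=1c(w), & c(1w)&=1d(w), & d(1w)&=1b(w).
\end{align*}
Since $d=bc$, we use $a,b,c$ as generators. The group $\Grig$ is a torsion group. It is transitive on $Y_n=\{0,1\}^n$, and the orbit $Y$ of $\rho=111\cdots$ consists of all sequences with finitely many zeros (see \cite{Gri84, BE}). The \emph{inverted orbit} of a word $h_1\cdots h_r$ in the generators is the set
\[\{\rho,\ h_1\rho,\ h_1h_2\rho,\ \dots,\ h_1\cdots h_r\rho\}.\]

\begin{theorem}[{\cite{Bar}, \cite[Proposition~4.4 and Lemma~4.9]{BE}}]\label{thm:BE}
There are constants $\alpha<0.768$ and $\kappa$ such that for all $r\geqslant 1$
\begin{enumerate}
\item $\gamma_{\Grig}(r)\leqslant\exp(\kappa r^\alpha)$,
\item the inverted orbit of a word of length at most $r$ has at most $\kappa r^\alpha$ points,
\item at most $\exp(\kappa r^\alpha)$ sets occur as inverted orbits of such words.
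\end{enumerate}
\end{theorem}

The paper \cite{BE} uses right actions, and one passes to our convention by reversing words.

We will also use that a generator changes at most one digit of a sequence, either the first digit or the one following the first zero. Consequently,
\begin{equation}\label{eq:digits}
\text{if $h\in\Grig$ and $|h|\leqslant r$, then all digits of $h\rho$ after the $r$--th are equal to $1$.}
\end{equation}

\subsection{The groups $\Gamma_n$}
Identify $U$ with the vertex group at $1\in F$, and write
\[U=V^a\times V^b\times V^c\times V^*\times W,\]
where the first four factors are copies of $V$ and $W=V\times V$. In this section, lengths in $\Gamma$ and its quotients refer to the generating set
\[\Sigma=F\cup V^a\cup V^b\cup V^c\cup V^*\cup W.\]
Let $\mN=\st(1)$, a symmetric subset of $F$. Homomorphisms from $F$ and $U$ to a common group extend to $\Gamma$ provided that the image of $U$ commutes with its conjugate by the image of each $f\in\mN\smallsetminus\{1\}$.

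Call $T\subseteq F$ \emph{spread} if $fT\cap T=\emptyset$ for all $f\in\mN\smallsetminus\{1\}$. A spread set $T$ remains spread when any element outside $\mN T$ is added. Since $|F|>40|\mN|$, such an element exists whenever $|T|\leqslant 40$. Choose a spread set
\[T=T_a\sqcup T_b\sqcup T_c\sqcup\{t_0\},\qquad |T_a|=|T_b|=|T_c|=5.\]
Let $\mI$ be the set of five-element subsets $Z\subseteq F\smallsetminus T$ such that $T\cup Z$ is spread, and put $I=\mI\sqcup\{0\}$.

We first define a homomorphism
\[\Gamma\to\Grig^F\rtimes\Sym(F),\qquad g\mapsto\bar g.\]
The group $F$ acts on itself by left translation, and $V^*$ and $W$ are sent to the identity. For $s\in\{a,b,c\}$ choose $t_s\in T_s$, and let $\tilde s\in\Grig^F$ be equal to $s$ at $t_s$ and trivial elsewhere. Send $V^s$ isomorphically onto $\tilde s\Alt(T_s)\tilde s$. This subgroup involves only the coordinates in $T_s$. As $T$ is spread, the required commutation relations hold.

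In this way $\Gamma$ acts on $F\times Y$ and on $F\times Y_n$. We call the first coordinate of a point its \emph{sheet}. An element of $\Sigma$ permutes the sheets and acts on each of them by one of $1,a,b,c$. For $t\in T_s\smallsetminus\{t_s\}$, some element of $V^s$ sends $(t,y)$ to $(t_s,sy)$. Hence both actions are transitive.

Let $\theta\colon F\times Y\to F\times Y_n$ be truncation to the first $n$ digits, and let $\theta'$ be $\theta$ followed by changing the last digit. Changing the last digit commutes with every automorphism of the binary tree, so both maps are equivariant. We take $\xi=(t_0,\rho)$ as the base point of $F\times Y$.

Next we perturb the finite action. Put
\[X_n=F\times Y_n\times I,\]
and for $x\in F\times Y_n$ call $[x]=\{x\}\times I$ the \emph{fibre} over $x$. We regard each $\bar g$ as a permutation of $X_n$ that preserves the last coordinate. This gives actions of $F,V^a,V^b,V^c$ on $X_n$. Put $y_*=1^{n-1}0$. Let $V^*$ act as the alternating group on each of the five-element sets
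\[Z\times\{y_*\}\times\{Z\},\qquad Z\in\mI,\]
and trivially elsewhere. Let $P_n\leqslant\Sym(X_n)$ be generated by these five actions.

\begin{definition}
Let $\Phi=[\theta\xi]$. The graph $\Lambda_n$ has as vertices the subsets $p\Phi\subseteq X_n$ with $p\in P_n$, and two vertices are adjacent when they are disjoint. Put
\[\Gamma_n=W_{\Lambda_n}\rtimes P_n.\]
\end{definition}

Every fibre is a vertex of $\Lambda_n$, and distinct fibres are adjacent.

\begin{lemma}\label{lem:psi}
The five actions above and the identification $W\to W_\Phi$ define a surjection $\psi_n\colon\Gamma\to\Gamma_n$. The complement of $\Lambda_n$ is connected.
\end{lemma}

\begin{proof}
To each of $V^a,V^b,V^c,V^*$ assign its support in $X_n$, and to $W$ assign $\Phi$. To the conjugate of a factor by $f\in F$, assign the $f$--translate of its set. Two of these groups have commuting images in $\Gamma_n$ whenever their sets are disjoint. Among the points with last coordinate $Z\in\mI$, the five sets lie in the sheets $T_a$, $T_b$, $T_c$, $Z$ and $\{t_0\}$ respectively. For last coordinate $0$ the same holds with $Z$ replaced by the empty set. These sets of sheets are pairwise disjoint and their union is spread. So $\psi_n$ is a homomorphism. Its image contains $P_n$ and $W_\Phi$, which generate $\Gamma_n$.

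Let $\sim$ be the smallest equivalence relation on $X_n$ for which every set $p\Phi$ lies in one class. It is $P_n$--invariant, and we must show that it has a single class. Let $z,z'\in Z\in\mI$. Some element of $V^*$ sends $(z,y_*,Z)$ to $(z',y_*,Z)$ and fixes $(z,y_*,0)$. It follows that the fibres $[z,y_*]$ and $[z',y_*]$ lie in the same class.

Fix $z_0\notin\mN T$. Every $z$ outside $\mN(T\cup\{z_0\})$ lies together with $z_0$ in a member of $\mI$. Since $17|\mN|<|F|/2$, one class contains $[z,y_*]$ for more than half of all $z\in F$. This class meets each of its $F$--translates, so it is $F$--invariant. It therefore meets the sheet $t_0$, which $V^a,V^b,V^c$ fix pointwise. Hence it is invariant under these groups as well. By transitivity on $F\times Y_n$, it contains every fibre.
\end{proof}

The lamps of $\Gamma_n$ start at $1^n$ and the perturbation takes place at $y_*$. A word of length less than $n$ cannot bring the two into contact, and this has the following consequences.

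\begin{proposition}\label{prop:local}
The groups $\Gamma_n$ have the following properties.
\begin{enumerate}
\item There is a constant $\kappa'$ such that $\gamma_{\Gamma_n}(r)\leqslant\exp(\kappa' r^\alpha\log r)$ whenever $n>r\geqslant 2$.
\item For every $g\in\Gamma$, the element $\psi_n(g)$ has finite order for all large $n$.
\item If $\bar g\xi=\xi$ and $n>|g|$, then $\psi_n(g)\in W_{\st(\Phi)}\rtimes\Stab_{P_n}(\Phi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g=\sigma_1\cdots\sigma_r$ with $\sigma_i\in\Sigma$, and let $n>r$. Put $g_i=\sigma_1\cdots\sigma_i$ and
\[O=\bigcup_{i=0}^r\bar g_i\,(F\times\{\rho\})\subseteq F\times Y.\]
We show that
\begin{equation}\label{eq:normalform}
\psi_n(g)=\ell\,q\,\bar g,
\end{equation}
where $\ell$ belongs to the finite group $\prod_{x\in\theta O}W_{[x]}$, and $q\in P_n$ is supported on the fibres over $\theta'O$ and commutes with $\ell$.

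Write $\psi_n(\sigma_i)=e_i\bar\sigma_i$. Here $e_i=\psi_n(\sigma_i)$ if $\sigma_i\in V^*\cup W$, and $e_i=1$ otherwise. Then
\[\psi_n(g)=\Big(\prod_{i=1}^r\bar g_{i-1}e_i\bar g_{i-1}^{-1}\Big)\bar g.\]
If $\sigma_i\in W$, then the $i$--th factor lies in the vertex group at $[\theta\bar g_{i-1}\xi]$. If $\sigma_i\in V^*$, then it is a permutation supported on the fibres over $\theta'\bar g_{i-1}(F\times\{\rho\})$. By \eqref{eq:digits}, the $n$--th digit of every point of $O$ is $1$, so $\theta O$ and $\theta'O$ are disjoint. Thus factors of the first kind commute with factors of the second kind. Collecting them gives \eqref{eq:normalform}.

(1). Fix a sheet $f$. Let $h_j\in\{1,a,b,c\}$ be the element by which $\bar\sigma_j$ acts on the sheet $\bar g_j^{-1}f$. The unique point of $\bar g_i(F\times\{\rho\})$ in the sheet $f$ is $(f,h_1\cdots h_i\rho)$. So $O$ meets each sheet in the inverted orbit of a word of length at most $r$.

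By Theorem~\ref{thm:BE}, we have $|O|\leqslant\kappa|F|r^\alpha$. Moreover, there are at most $\exp(\kappa|F|r^\alpha)$ possibilities for $O$ and at most $|F|!\exp(\kappa|F|r^\alpha)$ for $\bar g$. Given $O$, there are at most $|W|^{|O|}$ possibilities for $\ell$ and at most $(|O|\,|I|)!$ for $q$. As $F$ and $I$ depend on neither $n$ nor $r$, the product of these bounds has the required form.

(2). The group $\Grig^F\rtimes\Sym(F)$ is a torsion group, so $\bar g^k=1$ for some $k\geqslant 1$. For $n>|g^k|$, formula \eqref{eq:normalform} writes $\psi_n(g^k)$ as a product of two commuting elements of finite order.

(3). We have $\xi\in O$, so both $q$ and $\bar g$ preserve $\Phi$. Every fibre belongs to $\st(\Phi)$, so $\ell\in W_{\st(\Phi)}$.
\end{proof}

\subsection{Colourings}
Part (3) of the proposition will allow us to make any finitely generated subgroup of the stabiliser of $\xi$ finite. The next result shows that this suffices to control asymptotic dimension at a given scale.

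\begin{proposition}\label{prop:colour}
For every $r\geqslant 1$ there are a colouring $\chi$ of $\Gamma$ which factors through a finite quotient, a finitely generated subgroup $A\leqslant\Gamma$ fixing $\xi$, and a finite set $K\subseteq\Gamma$, such that $M_r(\chi)\subseteq KAK^{-1}$.
\end{proposition}

\begin{proof}
Put $m=r+1$. In this proof $\theta$ and $\theta'$ denote the maps to $F\times Y_m$. Let $\chi(g)$ be the last digit of $\bar g^{-1}\theta\xi$. This colouring factors through the action on the finite set $F\times Y_m$.

Let $D\subseteq F\times Y$ be the finite set of points whose digits in all positions $j\geqslant m$ are $1$. The maps $\theta$ and $\theta'$ send $D$ bijectively onto the sets of points with last digit $1$ and $0$ respectively.

\begin{claim}
Let $x,x'\in D$ and let $u\in\Gamma$ with $|u|\leqslant r$. If $\theta x=\bar u\,\theta x'$, or equivalently $\theta'x=\bar u\,\theta'x'$, then $x=\bar ux'$.
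\end{claim}

The points $x$ and $\bar ux'$ have the same sheet and the same first $m$ digits. Apply the letters of $u$ to $x'$ one at a time. It suffices to show that no step changes a digit after the $m$--th. Suppose otherwise, and let $x''$ be the point just before the first such step. Its digits after the $m$--th are all $1$, and the digit about to change follows its first zero. So its sequence begins with $1^{m-1}0$, which means that $\theta x''=\theta'(f,\rho)$ for some $f\in F$. If $u'$ is the product of the remaining letters, then
\[\theta x=\bar u'\theta x''=\theta'\big(\bar u'(f,\rho)\big).\]
Since $|u'|<m$, the right-hand side has last digit $0$ by \eqref{eq:digits}. The left-hand side has last digit $1$. This contradiction proves the claim.

For each $x\in D$ choose $k_x\in\Gamma$ with $\bar k_x\xi=x$, and put $K=\{k_x\mid x\in D\}$. Let $A$ be generated by the finite set
\[\{k_x^{-1}uk_{x'}\mid x,x'\in D,\ |u|\leqslant r,\ x=\bar ux'\}.\]
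Each of these elements fixes $\xi$.

Let $g_0,\dots,g_l$ be a monochromatic $r$--path, and put $u_i=g_i^{-1}g_{i+1}$. There are a map $\vartheta\in\{\theta,\theta'\}$ and points $x_i\in D$ such that $\bar g_i^{-1}\theta\xi=\vartheta x_i$ for all $i$. Then $\vartheta x_i=\bar u_i\vartheta x_{i+1}$, so the claim gives $x_i=\bar u_ix_{i+1}$. Hence
\[k_{x_0}^{-1}\,g_0^{-1}g_l\,k_{x_l}=\prod_{i=0}^{l-1}k_{x_i}^{-1}u_ik_{x_{i+1}}\in A.\qedhere\]
\end{proof}

\section{The limit group and applications}\label{sec:limit}

We now combine the preceding sections into a single inductive step. Along with each ample group we keep a finite quotient, which records the colourings constructed so far.

\begin{proposition}\label{prop:step}
Let $G$ be an ample group with a finite generating set $S$, and let $G\to E$ be a finite quotient. Let $r\geqslant 2$ and let $\eta$ be a subexponential function. Then $G\to E$ is a composite of surjections $G\to G'\to E'\to E$, with $G'$ ample and $E'$ finite, such that
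\begin{enumerate}
\item $\gamma_{G'}(R)\leqslant\exp(R^{0.77})$ and $\gamma_{E'}(R')\geqslant\eta(R')$ for some $R,R'\geqslant r$,
\item every non-trivial element of $G'$ of length at most $r$ has finite order and has non-trivial image in $E'$,
\item $G'$ has a colouring $\chi'$ which factors through $E'$, with $M_r(\chi')$ finite,
\item $G\to G'$ is virtually one-dimensional.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G\to\Gamma$ be given by Proposition~\ref{prop:sparse}, and choose an integer $\lambda\geqslant 1$ bounding the $\Sigma$--lengths of the images of the elements of $S$. Apply Proposition~\ref{prop:colour} with $\lambda r$ in place of $r$ to obtain $\chi$, $A$ and $K$. From here on, lengths refer to $S$.

The group $\Gamma$ contains $U*U$, so it has exponential growth. Choose $R'\geqslant r$ with $\gamma_\Gamma(R')\geqslant\eta(R')$. Graph products of finite groups are residually finite \cite{Gre}, and hence so is $\Gamma$. Choose a finite quotient $\bar\Gamma$ of $\Gamma$ through which $\chi$ factors, and in which the ball of radius $R'$ embeds. Let $E'$ be the image of $G$ in $\bar\Gamma\times E$. Since $\alpha<0.77$, there is $R\geqslant r$ with
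\begin{equation}\label{eq:R}
|E'|\exp\big(\kappa'(\lambda R)^\alpha\log(\lambda R)\big)\leqslant\exp(R^{0.77}).
\end{equation}

By Proposition~\ref{prop:local} we can choose $n>\lambda R$ so that all elements of $\Gamma_n$ of length at most $r$ have finite order, and so that
\[\psi_n(A)\leqslant W_{\st(\Phi)}\rtimes\Stab_{P_n}(\Phi).\]
By Lemma~\ref{lem:psi}, Proposition~\ref{prop:toample} applies to $\Gamma_n$. Let $\Gamma'=\Delta\rtimes P_n$ be the resulting ample quotient. Since $\st(\Phi)$ is a proper subset of $\Lambda_n$, Lemma~\ref{lem:simplex}(2) shows that $A$ has finite image in $\Gamma'$.

Define $G'$ to be the image of $G$ in $\Gamma'\times E'$. It surjects onto $\Gamma'$ with finite kernel, so it is finitely presented and ample.

(1). We have $\gamma_{G'}(R)\leqslant|E'|\,\gamma_{\Gamma_n}(R)$, so the first inequality follows from Proposition~\ref{prop:local}(1) and \eqref{eq:R}. The second holds by the choice of $\bar\Gamma$.

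(2). An element of $G$ of length at most $r$ has finite order in $\Gamma_n$, and hence in $\Gamma'\times E'$. If it is trivial in $E'$, then it is trivial in $\Gamma$ by the choice of $\bar\Gamma$, and so it is trivial in $G'$.

(3). The colouring $\chi$ induces a colouring of $E'$, and hence colourings $\chi'$ of $G'$ and $\chi_G$ of $G$. An $r$--path in $G$ maps to a $\lambda r$--path in $\Gamma$ with respect to $\Sigma$. Thus the image of $M_r(\chi_G)$ in $\Gamma$ lies in $KAK^{-1}$, and its image in $\Gamma'\times E'$ is finite. By Lemma~\ref{lem:colourquot}, the latter image is $M_r(\chi')$.

(4). Let $N\leqslant G$ consist of the elements which are trivial in $E'$ and map into $W_{\Lambda_n}$. This subgroup has finite index. By Lemma~\ref{lem:simplex}(3), the map $N\to\Gamma'\times\{1\}$ factors through a virtually free group. The image of $N$ in that group is again virtually free, and it maps into $G'$.
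\end{proof}

Theorem~\ref{thm:intromain} is the following theorem applied to the free group of rank two, which is ample by Example~\ref{ex:free}.

\begin{theorem}\label{thm:main}
Let $\eta$ be a subexponential function. Every ample group has a residually finite torsion quotient $G$ of intermediate growth such that
\[\asdim G=1,\qquad\hdq G=1,\qquad\cdq G=2,\]
and such that each of the inequalities $\gamma_G(r)\leqslant\exp(r^{0.77})$ and $\gamma_G(r)\geqslant\eta(r)$ holds for infinitely many $r$.
\end{theorem}

\begin{proof}
After enlarging $\eta$, we may assume that $\eta(r)\geqslant\exp(\sqrt r)$. Let $G_0$ be the given ample group, with a fixed finite generating set, and let $E_0$ be trivial. Given $G_k\to E_k$, apply Proposition~\ref{prop:step} with $r=k+2$ to obtain
\[G_k\to G_{k+1}\to E_{k+1}\to E_k.\]
Let $G$ be the direct limit of the groups $G_k$. For each $k$ the maps $G_j\to E_j\to E_k$, where $j\geqslant k$, are compatible. So $G_k\to E_k$ factors through $G$.

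We have $\gamma_{E_k}\leqslant\gamma_G\leqslant\gamma_{G_k}$ for all $k$. By part (1) of the proposition, each of the two inequalities holds infinitely often. The lower bound shows that $\gamma_G$ is bounded by no polynomial. The limit of $\log\gamma_G(r)/r$ exists by submultiplicativity, and the upper bound shows that it is zero. Thus $G$ has intermediate growth. By part (2), it is a residually finite torsion group.

The colouring of $G_{k+1}$ in part (3) factors through $E_{k+1}$, so it descends to a colouring $\chi_k$ of $G$. By Lemma~\ref{lem:colourquot}, the set $M_{k+2}(\chi_k)$ is finite. As $k$ is arbitrary, $\asdim G\leqslant 1$. Equality holds because $G$ is infinite and finitely generated.

By part (4) and Lemma~\ref{lem:hd}, we have $\hdq G\leqslant 1$ and $\cdq G\leqslant 2$. A finitely generated group with $\cdq\leqslant 1$ is virtually free \cite{Dun}, and $G$ is not. So $\cdq G=2$, and the inequality $\cdq G\leqslant\hdq G+1$ gives $\hdq G=1$.
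\end{proof}

\begin{corollary}\label{cor:alldim}
For every $n\geqslant 1$ there are uncountably many quasi-isometry classes of finitely generated torsion groups of intermediate growth and of asymptotic dimension $n$.
\end{corollary}

\begin{proof}
Let $G$ be as in Theorem~\ref{thm:main}. Then $G^n$ is a torsion group of intermediate growth. Asymptotic dimension is subadditive on products and monotone under coarse embeddings, and $\asdim\Z^n=n$ (see \cite{BD}). The Cayley graph of $G$ contains a bi-infinite geodesic, so $\Z^n$ embeds isometrically in $G^n$. Hence $\asdim G^n=n$.

Let $H_1,H_2,\dots$ be any sequence of groups of intermediate growth. The functions $r\mapsto j\,\gamma_{H_i}(jr)$, for $i,j\geqslant 1$, form a countable family of subexponential functions. A diagonal argument gives a subexponential function $\eta$ which eventually exceeds each of them. If $G$ is constructed from this $\eta$, then $\gamma_{G^n}$ is bounded by none of these functions. So $G^n$ is not quasi-isometric to any $H_i$.
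\end{proof}

\begin{remark}
The groups of Theorem~\ref{thm:main} are not finitely presented, by \cite{FW, Gen}. Finite subgroups are essential to the construction, so it says nothing about cohomological dimension over $\Z$. In particular, it leaves open the question in \cite{Deg} of whether an amenable group of finite integral cohomological dimension is virtually solvable. The upper bound $\exp(r^{0.77})$ is obtained only along a sparse sequence of radii.
\end{remark}

\begin{ques}
Is there a torsion-free group of intermediate growth and finite asymptotic dimension? Is there a group of intermediate growth and finite asymptotic dimension with $\gamma_G(r)\leqslant\exp(r^\beta)$ for some $\beta<1$ and all large $r$?
\end{ques}

\end{document}
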